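\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\covol}{covol}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sph}{\mathbb S}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\qq}{\mathfrak q}
\newcommand{\bfin}{b^{\mathrm{fin}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\title{Borsuk's conjecture fails for finite sets in dimension 44}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
In how few dimensions can a finite set violate Borsuk's conjecture?
A compact counterexample is known in dimension nine, but finite ones
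have been known only from dimension $63$ onwards. We prove that some
finite subset of $\R^{44}$ cannot be split into $45$ parts of smaller
diameter. Its points are projections onto lines in $\R^9$ defined over
a totally real number field. For $n\ge5$ we show by the circle method
that bounds for measurable sets without orthogonal pairs in $\R^n$ pass,
with arbitrarily small loss, to suitable finite sets of lines.
The recent double cap theorem then gives the result.
\end{abstract}
\maketitle

\section{Introduction}
In which dimensions $d$ does some finite set need more than $d+1$ parts
of smaller diameter? Borsuk \cite{Borsuk} asked whether $d+1$ parts
suffice for all bounded subsets of $\R^d$. For a finite set, the number
of parts needed is the chromatic number of the graph joining its
diametral pairs. Write $\bfin_d$ for the maximum of this number over
finite subsets of $\R^d$ with at least two points, and $b_d$ for the
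corresponding maximum over bounded sets.

The conjecture holds for $d\le3$. Chalmers \cite{Chalmers} and Tolmachev
\cite{Tolmachev} have recently proved $b_4\le6$. In 1993, Kahn and Kalai
\cite{KK} found finite counterexamples in high dimensions. A series of
improvements led to dimension $298$ \cite{HR}. Bondarenko
\cite{Bondarenko} then reached $65$ with a strongly regular graph.
Modifying his example, Jenrich and Brouwer \cite{JB} reached $64$ in 2014,
and Grinsztajn \cite{Grinsztajn} and Ji \cite{Ji} reached $63$ in 2026.

In September 2026, OpenAI \cite{OAI} proved $b_9\ge11$ using the compact
set of all projections onto lines in $\R^4$. That obstruction is
topological and disappears on passing to finite subsets: as we note
below, each of them splits into eight parts whose diameters are smaller
than that of the whole set. For finite sets the record has remained $63$.
We lower it as follows.

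\begin{theorem}\label{thm}
There is a finite subset of $\R^{44}$ which has no partition into at most
$45$ sets of strictly smaller diameter. Moreover, $\bfin_d\ge d+2$ for
every $d\ge44$.
\end{theorem}

We also use projections onto lines, following Kahn and Kalai. Let
$\Sph$ be the unit sphere of $\R^n$ and $\sigma$ its uniform probability
measure. For $u\in\Sph$ put $P_u=uu^{\mathsf T}/\sqrt2$. In the Frobenius norm,
\begin{equation}\label{veronese}
 \norm{P_u-P_v}^2=1-\ip uv^2 .
\end{equation}
The matrices $P_u$ lie on a sphere of squared radius $(n-1)/(2n)$ in an
affine space of dimension $n(n+1)/2-1$. Call a subset of $\Sph$
\emph{independent} if no two of its vectors are orthogonal. By
\eqref{veronese}, a finite subset is independent exactly when its image
has diameter less than one.

Witsenhausen \cite{Witsenhausen} asked for the supremum $\alpha_n$ of the
measures of measurable independent sets. Kalai
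\cite[Conjecture~2.8]{Kalai} conjectured that two opposite caps are optimal,
and pointed out the bearing of this on Borsuk's problem. The conjecture
was proved in October 2026 by Ibiapina, Gomes, Pio, Belo and Ferreira
\cite{IGPBF}. Their \emph{double cap theorem} states that, for $n\ge3$,
\begin{equation}\label{cap}
 \alpha_n=\sigma\{u\in\Sph:|u_1|>1/\sqrt2\}.
\end{equation}
This is the only recent result on which our proof depends. It gives
$\alpha_9<1/45$. However, a colouring of the sphere assembled from
colourings of its finite subsets need not be measurable, so \eqref{cap}
does not by itself produce a finite counterexample. Our main work is to
close this gap.

\begin{theorem}\label{transfer}
Let $n\ge5$.
\begin{enumerate}
\item[(a)] For every $\varepsilon>0$ there is a probability measure on a
finite set $V\subset\Sph$ which gives mass at most $\alpha_n+\varepsilon$
to every independent subset of $V$.
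\item[(b)] Every finite subset of $\Sph$ is a union of $k$ independent
sets if and only if $\Sph$ is, up to a null set, a union of $k$
measurable independent sets.
\end{enumerate}
\end{theorem}

The constant $\alpha_n$ in (a) is best possible, as one sees by rotating
a measurable independent set at random. A random rotation also proves
the ``if'' part of (b), for every $n$. In particular, pairs of opposite
open orthants split every finite subset of $\Sph$ into $2^{n-1}$
independent sets. For $n=4$ these are the eight parts mentioned above.

Theorem~\ref{transfer} has precedents for unit distances in Euclidean
space. Davies \cite{Davies} bounds ordinary chromatic numbers by
measurable obstructions. Li and Su \cite{LS}, adapting a transfer argument
of OpenAI, prove the planar analogue of (a). On the sphere there are no
translations to average over, and the rotation group is not amenable as
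a discrete group. We construct the finite sets arithmetically instead.

The first candidates are the directions of integer vectors in a large
ball. Congruences obstruct this choice: the vectors congruent to
$(1,0,\ldots,0)$ modulo two are pairwise nonorthogonal, although their
directions are equidistributed. We therefore replace $\Z$ by the integers
of a totally real field of large degree $m$ in which all small primes are
inert. The circle method over number fields, which goes back to Siegel
\cite{Siegel}, bounds the total effect of congruences by a quantity
exponentially small in $m$. Fields of large degree were also used, for a
different purpose, in OpenAI's disproof of the unit distance conjecture
\cite{Unit}.

Each vector now has $m$ conjugates, so the limiting object lives on a
product of $m$ spheres. In Section~\ref{sec:spheres} we prove a bound on
this product which is uniform in $m$. Section~\ref{sec:field} chooses the
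field, Section~\ref{sec:sums} estimates the exponential sums, and
Section~\ref{sec:finite} passes to the limit. No computer calculation is
needed.

\section{Products of spheres}\label{sec:spheres}
We show that a function on $\Sph^m$ which puts little weight on orthogonal
pairs has mean not much larger than $\alpha_n$. Let $\mu$ be the
rotation-invariant probability measure on orthogonal pairs of unit
vectors. Both its marginals are $\sigma$. For a Borel function
$F:\Sph^m\to[0,1]$ put
\[
 \EE(F)=\int F(u_1,\ldots,u_m)\,F(v_1,\ldots,v_m)\prod_{i=1}^m d\mu(u_i,v_i).
\]

\begin{proposition}\label{spheres}
Let $n\ge3$, $\varepsilon>0$ and $k\ge1$. There is an $\eta>0$ such that
the following hold for every $m\ge1$.
\begin{enumerate}
\item[(a)] If $F:\Sph^m\to[0,1]$ and $\EE(F)<\eta$, then
$\int F\,d\sigma^m\le\alpha_n+\varepsilon$.
\item[(b)] If $F_1,\ldots,F_k:\Sph^m\to[0,1]$ have sum one almost
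everywhere and $\EE(F_j)<\eta$ for all $j$, then $k$ measurable
independent sets cover almost all of $\Sph$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $m=1$ we use density points and compactness, as in the work of DeCorte
and Pikhurko \cite{DP}. Suppose first that $\EE(F)=0$, and put $E=\{F>0\}$.
Then $\mu(E\times E)=0$. We claim that the Lebesgue density points of $E$
form an independent set. This set differs from $E$ by a null set.

Suppose $u,v$ are orthogonal density points. For a Haar random
$R\in SO(n)$ the pair $(Ru,Rv)$ has law $\mu$. Condition $R$ to be within
distance $t$ of the identity in the operator norm. This event has measure
comparable to $t^{\dim SO(n)}$. Within each coset of the stabiliser of $u$
it has measure $O(t^{\dim SO(n-1)})$. Hence the conditional law of $Ru$
has density $O(t^{1-n})$, and it is supported within distance $t$ of $u$.
The conditional probability that $Ru\notin E$ therefore tends to zero
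with $t$. The same holds for $v$. Thus $\mu(E\times E)>0$, and this
contradiction proves the claim.

Next, $\EE(F)=\ip{TF}{F}$, where $TF(u)$ is the mean of $F$ on
$\Sph\cap u^\perp$. The operator $T$ annihilates spherical harmonics of
odd degree and multiplies those of degree $2j$ by
\[
 (-1)^j\prod_{i=0}^{j-1}\frac{2i+1}{2i+n-1}.
\]
These numbers tend to zero, so $T$ is compact on $L^2(\sigma)$.
Consequently $\EE$ is weakly continuous on the weakly compact set of
functions with values in $[0,1]$. By the claim, $\EE$ does not vanish on
the weakly closed subset where $\int F\,d\sigma\ge\alpha_n+\varepsilon/2$.
It is therefore at least some $c>0$ there. For $m=1$ and every $F$ we obtain
\begin{equation}\label{linear}
 \int F\,d\sigma^m\le\alpha_n+\varepsilon/2+\EE(F)/c .
\end{equation}
If no $k$ measurable independent sets cover almost all of $\Sph$, the same
reasoning gives a $c'>0$ such that, for $m=1$,
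\begin{equation}\label{linear2}
 \sum_{j=1}^k\EE(F_j)\ge c'
 \qquad\text{whenever $\textstyle\sum_jF_j=1$ almost everywhere.}
\end{equation}

Now let $m$ be arbitrary. Choose independent Haar random rotations
$R_1,\ldots,R_m$ and put $F^R(u)=F(R_1u,\ldots,R_mu)$. For a fixed
orthogonal pair $u,v$, the pairs $(R_iu,R_iv)$ are independent with law
$\mu$. So the expectations of $\int F^R\,d\sigma$ and $\EE(F^R)$ are
$\int F\,d\sigma^m$ and $\EE(F)$. Also, if $\sum_jF_j=1$ almost everywhere,
then almost surely $\sum_jF_j^R=1$ almost everywhere. Taking expectations
extends \eqref{linear} and \eqref{linear2} to all $m$, with the same
constants. It suffices to take $\eta\le c\varepsilon/2$ and, when
\eqref{linear2} applies, $\eta\le c'/k$.
\end{proof}

\section{Totally real fields}\label{sec:field}
The error caused by congruences will be expressed through the Dedekind
zeta function $\zeta_K(s)=\sum_{\qq}(N\qq)^{-s}$, where $\qq$ runs over
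the nonzero ideals of the ring of integers of $K$ and $N\qq$ is the norm.
From now on fix $n\ge5$. On any Euclidean space write
$g(x)=\exp(-\pi\norm x^2)$, and put
\[
 I=\int_{\R^n}\frac{g(x)}{\norm x}\,dx,\qquad
 J=\int_\R(1+t^2)^{-n/4}\,dt .
\]

\begin{proposition}\label{field}
For every $\eta>0$ there is a totally real number field $K$, of some
degree $m$, such that
\[
 (J/I)^m\bigl(\zeta_K(n/2-1)-1\bigr)<\eta .
\]
\end{proposition}

\begin{proof}
Put $h(t)=\Gamma(t-1/2)/\Gamma(t)$. Then $I=\sqrt\pi\,h(n/2)$ and
$J=\sqrt\pi\,h(n/4)$. Strict log-convexity of $\Gamma$ gives
$1/(t-1/2)<h(t)^2<1/(t-1)$ for $t>1$. Hence
\[
 (J/I)^2<\frac{2n-2}{n-4}\le8\le2^{n-2}.
\]
Thus $J/I<2^s$, where $s=n/2-1>1$. The Riemann zeta function satisfies
$\zeta(t)-1\le3\cdot2^{-t}$ for $t\ge2$. We can therefore fix $m\ge2$ with
$(J/I)^m(\zeta(ms)-1)<\eta$.

Let $P\ge2$. By the Chinese remainder theorem there is an $r\in\Z[X]$ of
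degree less than $m$ such that $X^m+r$ is irreducible modulo every prime
$p\le P$. For a positive integer $Q$ divisible by all these primes put
\[
 \varphi(X)=\prod_{j=1}^m(X-jQ)+r(X).
\]
This polynomial is congruent to $X^m+r$ modulo $Q$, so it is irreducible.
As $Q\to\infty$ the coefficients of $Q^{-m}\varphi(QX)$ tend to those of
$\prod_j(X-j)$. For large $Q$ all roots of $\varphi$ are therefore real,
and one of them generates a totally real field $K$ of degree $m$.

The residue field of a prime ideal above $p\le P$ contains a root of
$X^m+r$, so its degree is $m$. Thus $p$ is inert, and its Euler factor in
$\zeta_K(s)$ is $(1-p^{-ms})^{-1}$. Above any other prime there are at most
$m$ prime ideals. Hence
\[
 \zeta_K(s)\le\zeta(ms)\prod_{p>P}(1-p^{-s})^{-m}.
\]
Since $m$ is fixed, the product tends to one as $P\to\infty$.
\end{proof}

\section{Exponential sums}\label{sec:sums}
We count orthogonal pairs of algebraic vectors by an integral over a torus,
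and bound the part of the integral away from zero. Fix a totally real
field $K$ of degree $m$ with ring of integers $\OO$. Its real embeddings
identify $K$ with a subring of $\R^m$, where multiplication is
coordinatewise. For $t\in\R^m$ put $\Tr t=\sum_it_i$ and
$e(t)=\exp(2\pi i\Tr t)$. The scalar product on $\R^m$ is $\Tr(st)$.

Let $D$ be the covolume of the lattice $\OO$. Its dual lattice $\OO^*$ has
covolume $1/D$ and is a fractional ideal of $K$, the inverse different.
Put $\T=\R^m/\OO^*$, with the measure induced by Lebesgue measure.
For any lattice $M$, let $M^*$ be its dual within its linear span and put
$\Theta(M)=\sum_{v\in M}g(v)$. For $b$ in this span, Poisson summation gives
\begin{equation}\label{poisson}
 \sum_{v\in M}g(v+b)\le\frac{\Theta(M^*)}{\covol M}.
\end{equation}

Let $L$ be a large real number. Give $t\in\OO$ the weight
$w(t)=DL^{-m}g(t/L)$. Again by Poisson summation,
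\begin{equation}\label{what}
 \widehat w(\xi):=\sum_{t\in\OO}w(t)e(\xi t)
 =\sum_{z\in\OO^*}g\bigl(L(\xi-z)\bigr).
\end{equation}
Thus $0<\widehat w(\xi)\le Z$, where $Z=\sum_tw(t)=\Theta(L\OO^*)$ tends to
one as $L\to\infty$. For $x,y\in\OO^n$ put $W(x)=\prod_jw(x_j)$ and
$x\cdot y=\sum_jx_jy_j\in\OO$. For $A\subset\OO^n$ define the following
functions on $\T$:
\[
 S_A(\xi)=\sum_{x,y\in A}W(x)W(y)\,e(\xi\,x\cdot y),\qquad
 \theta(\xi)=\sum_{s\in\OO}w(s)\widehat w(\xi s).
\]

\subsection{Pointwise bounds}
The positivity of $\widehat w$ gives an estimate which does not depend on $A$.

\begin{lemma}\label{cs}
For all $A\subset\OO^n$ and $\xi\in\T$ we have
$|S_A(\xi)|\le Z^n\theta(\xi)^{n/2}$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz,
\begin{align*}
 |S_A(\xi)|^2
 &\le Z^n\sum_{x\in\OO^n}W(x)\Bigl|\sum_{y\in A}W(y)e(\xi\,x\cdot y)\Bigr|^2\\
 &=Z^n\sum_{y,y'\in A}W(y)W(y')\prod_{j=1}^n\widehat w\bigl(\xi(y_j-y_j')\bigr).
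\end{align*}
All terms are positive, so we may extend the last sum to $y,y'\in\OO^n$.
It then becomes the $n$th power of
\[
 \sum_{t,t'\in\OO}w(t)w(t')\widehat w\bigl(\xi(t-t')\bigr)
 =\sum_{s\in\OO}w(s)\widehat w(\xi s)^2\le Z\theta(\xi).\qedhere
\]
\end{proof}

We next bound $\theta(\xi)$ in terms of an approximation to $\xi$ from $K$.
For $a\in K$ let $\qq_a=\{s\in\OO:as\in\OO^*\}$. This nonzero ideal plays
the role of a denominator, and it depends only on $a$ modulo $\OO^*$.
For $\beta\in\R^m$ put
\[
 \omega(\beta)=\prod_{i=1}^m(1+\beta_i^2)^{-1/2},\qquad
 M=\{(s/L,\beta s/L):s\in\qq_a\},\qquad
 \Theta_L(a,\beta)=\Theta(M^*).
\]
Here $M$ is a lattice of rank $m$ in $\R^m\times\R^m$. For fixed $a$ and
$\beta$, its dual is $L$ times a fixed lattice, so
\begin{equation}\label{toone}
 \Theta_L(a,\beta)\longrightarrow1\qquad(L\to\infty).
\end{equation}

\begin{lemma}\label{theta}
If $\xi=a+\beta/L^2$ with $a\in K$ and $\beta\in\R^m$, then
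\begin{equation}\label{thetabound}
 \theta(\xi)\le\frac{\omega(\beta)}{N\qq_a}\,\Theta_L(a,\beta)^2 .
\end{equation}
There is a constant $C_K$ such that, for all sufficiently large $L$, every
$\xi\in\R^m$ has such a representation with $\Theta_L(a,\beta)\le C_K$.
\end{lemma}

\begin{proof}
The lattice
\[
 \Lambda=\bigl\{\bigl(s/L,\,L(\xi s-z)\bigr):s\in\OO,\ z\in\OO^*\bigr\}
 \subset\R^m\times\R^m
\]
has covolume one, and \eqref{what} gives $\theta(\xi)=DL^{-m}\Theta(\Lambda)$.
Let $U=\{(t,\beta t):t\in\R^m\}$. The vector of $\Lambda$ indexed by $(s,z)$
lies in $U$ exactly when $z=as$. Hence
\[
 \Lambda\cap U=M,\qquad \covol M=\frac{DL^{-m}N\qq_a}{\omega(\beta)}.
\]

The isometry $\iota(t,t')=(-t',t)$ maps $U$ onto $U^\perp$. If
$v,v'\in\Lambda$ are indexed by $(s,z)$ and $(s',z')$, then
\[
 \ip{\iota v}{v'}=\Tr(zs'-sz')\in\Z .
\]
Letting $v$ run over $M$ shows that the orthogonal projection of $\Lambda$
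to $U^\perp$ is contained in $\iota M^*$. Each nonempty fibre of this
projection is a coset of $M$. Applying \eqref{poisson} on each fibre gives
$\Theta(\Lambda)\le\Theta(M^*)^2/\covol M$, which is \eqref{thetabound}.

For the second assertion, Minkowski's theorem gives a nonzero
$v\in\Lambda\cap[-1,1]^{2m}$. Let it be indexed by $(s,z)$. When $L$ is so
large that $\OO^*\cap[-1/L,1/L]^m=\{0\}$, we must have $s\ne0$. Take $a=z/s$
and $\beta=L^2(\xi-a)$, so that $s\in\qq_a$ and $v\in M$.

Fix a $\Z$-basis $b_1,\ldots,b_m$ of $\OO$. Multiplying both halves of $v$
by the $b_j$ gives $m$ linearly independent vectors of $M$. Their lengths
are at most a constant $c_K$ depending only on the field. A nonzero vector
of $M^*$ has a nonzero integer scalar product with one of them, and so has
length at least $1/c_K$. Thus $M^*$ is a $1/c_K$-separated subset of an
$m$-dimensional space, which bounds $\Theta(M^*)$ in terms of $K$ alone.
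\end{proof}

\subsection{The integral away from zero}
For $H>0$ put $B_H=[-H,H]^m$. For large $L$ the box $L^{-2}B_H$ maps
injectively to $\T$. Write $\T_H$ for the complement of its image.

\begin{proposition}\label{minor}
For every $H>0$,
\[
 \limsup_{L\to\infty}L^{2m}\int_{\T_H}\theta(\xi)^{n/2}\,d\xi
 \le J^m\bigl(\zeta_K(n/2-1)-1\bigr)
   +\int_{\R^m\setminus B_H}\omega(\beta)^{n/2}\,d\beta .
\]
\end{proposition}

\begin{proof}
Put $G_L(a,\beta)=0$ if $a\in\OO^*$ and $\beta\in B_H$. Otherwise put
\[
 G_L(a,\beta)=\left(\frac{\omega(\beta)}{N\qq_a}\right)^{n/2}
               \min\{\Theta_L(a,\beta),C_K\}^n .
\]
This depends only on $\beta$ and the class of $a$ modulo $\OO^*$.
For large $L$ and $\xi$ representing a point of $\T_H$, Lemma~\ref{theta}
bounds $\theta(\xi)^{n/2}$ by one term of the nonnegative periodic sum
$\sum_{a\in K}G_L(a,L^2(\xi-a))$. Integrating this sum over $\T$ gives
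\begin{equation}\label{unfold}
 L^{2m}\int_{\T_H}\theta(\xi)^{n/2}\,d\xi
 \le\sum_{a\in K/\OO^*}\int_{\R^m}G_L(a,\beta)\,d\beta .
\end{equation}

We have $\int\omega^{n/2}=J^m$. The classes with $\qq_a=\qq$ lie in the
group $\qq^{-1}\OO^*/\OO^*$ of order $N\qq$, and $\qq_a=\OO$ precisely for
the zero class. Hence
\[
 \sum_{0\ne a\in K/\OO^*}(N\qq_a)^{-n/2}\le\zeta_K(n/2-1)-1,
\]
which is finite because $n\ge5$. We may therefore apply dominated
convergence to the right side of \eqref{unfold}, and \eqref{toone} gives
the result.
\end{proof}

\section{Finite sets}\label{sec:finite}
A vector $x\in\OO^n$ has conjugates $x^1,\ldots,x^m\in\R^n$, and we regard
it as a point of $(\R^n)^m$. The coordinates of $x\cdot y$ are the scalar
products $\ip{x^i}{y^i}$. We use this formula to define $x\cdot y$ on all
of $(\R^n)^m$. For $x,y\in\OO^n$, injectivity of the first embedding gives
\begin{equation}\label{conj}
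 x\cdot y=0\quad\Longleftrightarrow\quad\ip{x^1}{y^1}=0 .
\end{equation}

\subsection{Limits of independent sets}
Let $\gamma$ be the probability measure with density $g$ on $(\R^n)^m$.
Let $\gamma_L$ have mass $W(x)$ at $x/L$ for each $x\in\OO^n$. Convergence
of Riemann sums, together with $Z\to1$, shows that $\gamma_L\to\gamma$
weakly, that is, against bounded continuous functions.

We also need the probability measure
\[
 d\lambda(x)=I^{-m}\prod_{i=1}^m\norm{x^i}^{-1}\,d\gamma(x).
\]
Under $\lambda$ we have $x^i=r_iu_i$, where all the variables are
independent, $u_i$ has law $\sigma$, and $r_i$ has density proportional to
$r^{n-2}\exp(-\pi r^2)$. For a Borel function $f:(\R^n)^m\to[0,1]$ let
$\bar f(u_1,\ldots,u_m)$ be the mean of $f(r_1u_1,\ldots,r_mu_m)$ over the
radii. Thus $\int\bar f\,d\sigma^m=\int f\,d\lambda$.

\begin{proposition}\label{limit}
For a sequence of values $L\to\infty$, let $A_L\subset\OO^n$ satisfy
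$x\cdot y\ne0$ for all $x,y\in A_L$. Along a subsequence, the restrictions
of $\gamma_L$ to $L^{-1}A_L$ converge weakly to $f\gamma$, where
$0\le f\le1$ and
\[
 \EE(\bar f)\le(J/I)^m\bigl(\zeta_K(n/2-1)-1\bigr).
\]
\end{proposition}

\begin{proof}
The restrictions are dominated by the measures $\gamma_L$, so they are
tight. A subsequence converges weakly to a measure dominated by $\gamma$,
which we write as $f\gamma$ with $f$ Borel. The product measures also
converge. Hence, for each $\beta\in\R^m$,
\[
 S_{A_L}(\beta/L^2)\longrightarrow
 \Phi(\beta):=\iint f(x)f(y)\,e(\beta\,x\cdot y)\,d\gamma(x)\,d\gamma(y).
\]
The convergence is bounded, since $|S_{A_L}|\le Z^{2n}$. Lemma~\ref{cs},
\eqref{thetabound} with $a=0$, and \eqref{toone} give
$|\Phi|\le\omega^{n/2}$. In particular $\Phi$ is integrable.

For $x,y\in A_L$ the character $\xi\mapsto e(\xi\,x\cdot y)$ of $\T$ is
nontrivial. Thus $\int_\T S_{A_L}=0$, and Lemma~\ref{cs} gives, for large $L$,
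\[
 \Bigl|\int_{B_H}S_{A_L}(\beta/L^2)\,d\beta\Bigr|
 \le Z^nL^{2m}\int_{\T_H}\theta(\xi)^{n/2}\,d\xi .
\]
Let $L\to\infty$ and then $H\to\infty$. By Proposition~\ref{minor},
\begin{equation}\label{small}
 \Bigl|\int_{\R^m}\Phi(\beta)\,d\beta\Bigr|
 \le J^m\bigl(\zeta_K(n/2-1)-1\bigr).
\end{equation}

It remains to identify this integral with $I^m\EE(\bar f)$. For $\tau>0$
define the symmetric bilinear form
\[
 Q_\tau(f_1,f_2)=\iint f_1(x)f_2(y)\,\tau^{-m}g(x\cdot y/\tau)
                  \,d\gamma(x)\,d\gamma(y).
\]
By Fubini's theorem $Q_\tau(f,f)=\int\Phi(\beta)g(\tau\beta)\,d\beta$,
which tends to $\int\Phi$ as $\tau\to0$.

Fix $x$ with all $x^i\ne0$, and let $y$ have law $\gamma$. Write
\[
 y^i=t_i\,x^i/\norm{x^i}^2+y^i_\perp,\qquad t_i=\ip{x^i}{y^i}.
\]
The variables $t_i$ and $y^i_\perp$ are all independent. The density of
$t_i$ is $g(t/\norm{x^i})/\norm{x^i}$, with maximum $1/\norm{x^i}$ at zero.
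The vector $y^i_\perp$ has density $g$ on the hyperplane $(x^i)^\perp$.
Its direction is therefore uniform in that hyperplane, and its length is
independent of its direction and has the law of $r_i$.
Integrating first in $y$ gives
\begin{equation}\label{uniform}
 |Q_\tau(f_1,f_2)|\le I^m\norm{f_1}_{L^1(\lambda)}\norm{f_2}_\infty .
\end{equation}
For a continuous $h:(\R^n)^m\to[0,1]$, the same decomposition and dominated
convergence give
\[
 \lim_{\tau\to0}Q_\tau(h,h)
 =I^m\int h(x)\,\mathbb E\,h(y_\perp)\,d\lambda(x)=I^m\EE(\bar h).
\]
By \eqref{uniform}, replacing $h$ by $f$ changes $Q_\tau(h,h)$ by at most
$2I^m\norm{f-h}_{L^1(\lambda)}$. The change in $I^m\EE(\bar h)$ obeys the
same bound, since the marginals of $\mu$ are $\sigma$. Approximating $f$ in
$L^1(\lambda)$ by such functions $h$ gives $\int\Phi=I^m\EE(\bar f)$.
Now \eqref{small} completes the proof.
\end{proof}

\subsection{The counterexample}
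We now combine the three estimates. The order of the choices matters:
first $\eta$, then the field, and finally $L$.

\begin{proof}[Proof of Theorem~\ref{transfer}]
Take $\eta$ from Proposition~\ref{spheres}, applied with $\varepsilon/2$
and $k$. Take $K$ from Proposition~\ref{field}. Every limit $f$ in
Proposition~\ref{limit} then satisfies $\EE(\bar f)<\eta$.
For nonzero $x\in\OO^n$ put $u(x)=x^1/\norm{x^1}\in\Sph$. By \eqref{conj},
any set of vectors whose image under $u$ is independent satisfies the
hypothesis of Proposition~\ref{limit}.

For (a), choose a continuous function $\psi\ge0$ of compact support on
$(\R^n)^m$ such that
\[
 \psi(0)=0,\qquad \psi\gamma\le\lambda,\qquad
 (\alpha_n+\varepsilon)\int\psi\,d\gamma>\alpha_n+\varepsilon/2 .
\]
A continuous cutoff of the density of $\lambda$ with respect to $\gamma$
has these properties. Give $x\in\OO^n$ the weight $\psi(x/L)W(x)$. Only
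finitely many weights are nonzero, and their sum tends to
$\int\psi\,d\gamma$. For large $L$, normalise them and take their image
under $u$. This gives a finitely supported probability measure $p_L$ on $\Sph$.

Suppose that for arbitrarily large $L$ some independent set has
$p_L$-mass greater than $\alpha_n+\varepsilon$. Apply
Proposition~\ref{limit} to the preimages of these sets under $u$.
The limit $f$ satisfies
\[
 \int\bar f\,d\sigma^m=\int f\,d\lambda\ge\int f\psi\,d\gamma
 \ge(\alpha_n+\varepsilon)\int\psi\,d\gamma>\alpha_n+\varepsilon/2,
\]
contrary to Proposition~\ref{spheres}(a). Thus $p_L$ has the required
property for all large $L$.

For (b), suppose every finite subset of $\Sph$ is a union of $k$
independent sets. Partition $\{x\in\OO^n:0<\norm x\le L^2\}$ into $k$ sets
with independent images under $u$. The total weight $W$ of the omitted
vectors tends to zero. Along a common subsequence,
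Proposition~\ref{limit} therefore gives limits $f_1,\ldots,f_k$ with sum
one almost everywhere. Proposition~\ref{spheres}(b) applies to
$\bar f_1,\ldots,\bar f_k$ and gives the measurable cover. Conversely, if
$k$ independent sets cover almost all of $\Sph$, a random rotation almost
surely moves a given finite set into their union.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Let $n=9$. The variable $|u_1|$ has density $\frac{35}{16}(1-t^2)^3$ on
$[0,1]$, so \eqref{cap} gives
\[
 \alpha_9=1-\frac{35}{16}\int_0^{1/\sqrt2}(1-t^2)^3\,dt
         =1-\frac{177}{128\sqrt2}.
\]
This is less than $1/45$, because
\[
 (45\cdot177)^2=63\,441\,225>63\,438\,848=2\,(44\cdot128)^2 .
\]
Theorem~\ref{transfer}(a) gives a probability measure on a finite set
$V\subset\Sph$ for which every independent subset has mass less than $1/45$.
Hence $V$ contains an orthogonal pair and is not a union of $45$
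independent sets. By \eqref{veronese}, the set $X=\{P_u:u\in V\}$ has
diameter one and is not a union of $45$ sets of smaller diameter. It lies
in an affine space of dimension $44$, on a sphere of squared radius $4/9$.

To increase the dimension we follow Hinrichs and Richter
\cite[Lemma~9]{HR}; see also \cite[Section~5]{Chalmers}. Suppose a set of
diameter one lies on a sphere of squared radius $\rho\le1/2$. In one more
dimension, add a point at height $\sqrt{1-\rho}$ above the centre. It is at
distance one from all the old points, so the number of parts needed rises
by one. The new set lies on a sphere of squared radius
$1/(4-4\rho)\le1/2$. Repeating this step, starting from $X$, gives
$\bfin_d\ge d+2$ for all $d\ge44$.
\end{proof}

Adding further matrices $P_u$ to $X$ does not change its diameter. One can
thus take the lines spanned by all nonzero vectors of $\OO^9$ whose
conjugates lie in a sufficiently large ball. The compactness arguments
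give no explicit bound on the degree of $K$ or on the number of points.

\section{Concluding remarks}
The same proof gives $\bfin_d\ge\lceil1/\alpha_n\rceil$ whenever $n\ge5$ and
$d\ge n(n+1)/2-1$. The values near the threshold are as follows.
\begin{center}
\begin{tabular}{@{}rrlr@{}}
\hline
$n$ & $d$ & $\alpha_n$ & $\lceil1/\alpha_n\rceil$\\
\hline
8  & 35 & $1/2-22/(15\pi)$        & 31\\
9  & 44 & $1-177/(128\sqrt2)$     & 46\\
10 & 54 & $1/2-32/(21\pi)$        & 67\\
11 & 65 & $1-2867/(2048\sqrt2)$   & 99\\
\hline
\end{tabular}
\end{center}
A cap of angular radius $\phi\le\pi/2$ has measure at most
$\frac12\sin^{n-1}\phi$, so $\alpha_n\le2^{-(n-1)/2}$. For $d\ge14$ we may
take $n>\sqrt{2d}-3/2$, which gives
\[
 \bfin_d\ge2^{\sqrt{d/2}-5/4}>0.4\cdot1.632^{\sqrt d}.
\]
For comparison, the finite sets obtained by the polynomial method in
\cite{AKKR} give the base $1.37$, or $1.3839$ along a subsequence.

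Theorem~\ref{thm} does not decide whether $b_4$ is five or six, and it does
not lower the dimension nine for compact sets. Since
Theorem~\ref{transfer}(a) is sharp, no weighting of lines in $\R^n$ with
$n\le8$ can force more than $n(n+1)/2$ parts. The number of parts may
nevertheless exceed what weights detect, and Theorem~\ref{transfer}(b)
turns its determination into a measurable problem.

\smallskip\noindent\emph{Can fifteen measurable sets without orthogonal
pairs cover almost all of the unit sphere in $\R^5$?}

\smallskip
The sixteen pairs of opposite orthants form such a cover with one set
more. If fifteen sets do not suffice, then Theorem~\ref{transfer}(b) and
\eqref{veronese} give a finite counterexample in dimension $14$.

\end{document}
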